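\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,cite,indentfirst}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\rr}{\mathbb{R}^2}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cV}{\mathcal V}
\newcommand{\one}{\mathbf 1}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\pf}{{\it Proof.} }
\newcommand{\epf}{\hfill$\Box$\medskip}

\title{On Non-Uniqueness of Leray--Hopf Solutions to the Cauchy Problem of Two-Dimensional Density-Dependent Magnetohydrodynamic and Navier--Stokes Equations}
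\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the nonhomogeneous incompressible magnetohydrodynamic (MHD) and Navier--Stokes equations in the plane, with constant viscosity and no external force. For every finite $p$ we give explicit finite-energy data, with density locally in $L^p$, from which uncountably many Leray--Hopf solutions start. All of them satisfy the energy equality and are strong for positive time. The density may be bounded away from zero, or may tend to vacuum at infinity. Hence the $L^\infty$ bound on the density in the two-dimensional uniqueness theory cannot be replaced by any other Lebesgue bound.
\end{abstract}

\textbf{Math Subject Classification}: 35Q35; 35A02; 76D03; 76E17; 76W05.

\section{Introduction and main results}

A planar incompressible conducting fluid of variable density is governed by
\begin{equation}\label{mhd}
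\begin{cases}
\rho_t+\dv(\rho u)=0,\\
(\rho u)_t+\dv(\rho u\otimes u)+\na P=\mu\Delta u+H\cdot\na H-\frac12\na|H|^2,\\
H_t-\nu\Delta H+u\cdot\na H-H\cdot\na u=0,\\
\dv u=\dv H=0.
\end{cases}
\end{equation}
The unknowns are the density $\rho$, the velocity $u$, the magnetic field $H$ and the pressure $P$. The viscosity $\mu$ and the resistivity $\nu$ are positive constants. We pose \eqref{mhd} on $\rr$ with
\begin{equation}\label{ic}
(\rho,\rho u,H)|_{t=0}=(\rho_0,\rho_0u_0,H_0).
\end{equation}
For $H=0$ this is the Cauchy problem for the density-dependent Navier--Stokes equations.

When the density is constant, finite-energy solutions are unique in two dimensions; see Sermange--Temam \cite{ST}. For variable density, weak solutions were constructed by Lions \cite{Lions} and, with a magnetic field, by Gerbeau--Le Bris \cite{GL}, and Lions asked whether they are still unique in the plane. The first answers concerned more regular data. L\"u--Xu--Zhong \cite{LXZ1} obtained a unique local strong solution of \eqref{mhd}--\eqref{ic} with vacuum at infinity, and showed in \cite{LXZ2} that it is global. For $H=0$ and $u_0\in H^1$, Danchin--Mucha \cite{DM} and Hao--Shao--Wei--Zhang \cite{HSWZ1} treated densities that are merely bounded, and Adogbo--Mucha--Szlenk \cite{AMS} allowed certain unbounded densities of Yudovich type. At the energy level, Hao--Shao--Wei--Zhang \cite{HSWZ2} proved uniqueness for $H=0$ and $u_0\in L^2$ under the condition
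\begin{equation}\label{bdd}
0<\inf\rho_0\le\sup\rho_0<\infty.
\end{equation}
\v Skondri\'c \cite{Sk} gave another proof, and Violini \cite{Vi} treated Lipschitz patches surrounded by vacuum.

In the opposite direction, Li \cite{Li} recently constructed non-unique weak solutions whose density lies in $L^p$ with $p$ close to one, with no energy inequality imposed. It is left open there whether uniqueness persists for large $p$, or for solutions that obey the energy inequality. The purpose of this paper is to show that it fails even when both restrictions are imposed together.

We work with the following class of solutions.

\begin{definition}
A triple $(\rho,u,H)$ is a Leray--Hopf solution on $[0,T]$ if $0\le\rho\in L^\infty(0,T;L^1_{\rm loc})$, $u\in L^2(0,T;H^1_{\rm loc})$, \eqref{mhd}--\eqref{ic} hold in the sense of distributions, and for all $t\in[0,T]$
\begin{equation}\label{energy}
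\frac12\int(\rho|u|^2+|H|^2)(t)\,dx+\int_0^t\!\!\int(\mu|\na u|^2+\nu|\na H|^2)\,dx\,ds\le\frac12\int(\rho_0|u_0|^2+|H_0|^2)\,dx<\infty.
\end{equation}
\end{definition}

Function spaces are taken over $\rr$. We write $(r,\theta)$ for polar coordinates, $x^\perp=(-x_2,x_1)$ and $\na^\perp=(-\pa_2,\pa_1)$.

\begin{theorem}\label{t1}
Let $0<\alpha<1$ and $\beta\triangleq2-\alpha$. There is $R_0=R_0(\alpha)$ with the following property. Let $R\ge R_0$ and $\kappa\ge0$, and suppose that
\begin{equation}\label{data}
\begin{cases}
\rho_0=\rho_0(r)\text{ is smooth and positive for }r>0,\\
\rho_0=r^{-\alpha}\text{ for }r\le1,\qquad r^\kappa\rho_0\text{ is constant for large }r,\\
u_0=2\beta\mu R\,\chi(r)\,r^{-\beta}x^\perp,\qquad\chi\in C_c^\infty([0,1)),\quad\chi=1\text{ near }0,\\
H_0\in C_c^\infty\text{ is a radial function times }x^\perp.
\end{cases}
\end{equation}
Then for some $T>0$ the problem \eqref{mhd}--\eqref{ic} has Leray--Hopf solutions $(\rho^c,u^c,H^c)$ on $[0,T]$, indexed by $c\in\mathbb C$ with $|c|\le1$, no two of which coincide on any interval $(0,T')$. Each of them satisfies \eqref{energy} with equality, and
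\begin{equation}\label{reg}
\begin{cases}
\frac12\rho_0\le\rho\le2\rho_0,\qquad\sqrt{\rho_0}\,u,\ H\in C([0,T];L^2),\\
\sqrt\rho\,u_t,\ \na^2u,\ \na P,\ \na^2H\in L^2(\tau,T;L^2)\quad\text{for every }\tau\in(0,T).
\end{cases}
\end{equation}
\end{theorem}

\begin{remark}
The energy is finite because $\rho_0|u_0|^2$ is a multiple of $r^{\alpha-2}$ near the origin. The data are singular at that point only. For $\kappa>3$ they have the decay at infinity required in \cite{LXZ1}.
\end{remark}

Taking $H_0=0$ and $\alpha$ small, we obtain the following statement for the Navier--Stokes equations.

\begin{theorem}\label{t2}
Let $1\le p<\infty$ and $\varepsilon>0$. There are data $(\rho_0,u_0)$, smooth outside the origin, with $\rho_0-1$ and $u_0$ compactly supported and
\[
\rho_0\ge1,\qquad\|\rho_0-1\|_{L^p}+\|\sqrt{\rho_0}\,u_0\|_{L^2}<\varepsilon,
\]
for which \eqref{mhd}--\eqref{ic} with $H=0$ has uncountably many Leray--Hopf solutions on a common time interval, all satisfying the energy equality. The same conclusion holds for some data with $(1+|x|)^2\rho_0\in L^1\cap L^p$.
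\end{theorem}

\begin{remark}
Thus the upper bound in \eqref{bdd} is optimal in the Lebesgue scale, even for data close to the state of rest. Our densities belong to $L^p_{\rm loc}$ exactly when $p<2/\alpha$. We do not settle the case of unbounded densities that belong to every $L^p_{\rm loc}$.
\end{remark}

Let us describe the proof. The system has a scaling that fixes the density $r^{-\alpha}$, and for every $\alpha>0$ the corresponding self-similar velocities have locally finite energy. This makes it possible to use, in two dimensions, the idea of Jia--\v Sver\'ak \cite{JS} that an unstable self-similar solution leads to non-uniqueness. That idea was carried out with an external force by Vishik \cite{Vishik} for the Euler equations and by Albritton--Bru\'e--Colombo \cite{ABC1} for the three-dimensional Navier--Stokes equations. Hou--Wang--Yang \cite{HWY} treated the unforced three-dimensional problem with computer assistance.

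We need neither a force nor a computer. The self-similar solution is an explicit vortex with a heavy core, and the centrifugal force drives a Rayleigh--Taylor instability, a mechanism known in fluid mechanics \cite{JFC,SFMJ}. The main task is to produce an actual eigenvalue, since for the rigidly rotating inviscid core the instability lies in the continuous spectrum. We show that a wave is trapped between two radii, by viscosity on the inside and by differential rotation on the outside (see \eqref{coer}). As $R\to\infty$, the problem in the variable $\log r$ converges to a Dirichlet problem on an interval, whose first eigenvalue forces instability. To reach finite total energy we use an inner--outer decomposition modelled on \cite{ABC2}. The density is obtained from the exact particle flow, and a weighted Stokes estimate keeps it comparable to $\rho_0$ at the singular point.

Section 2 contains auxiliary estimates and the rotationally symmetric solution. Section 3 treats the linearized problem. The two theorems are proved in Section 4.

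\section{Preliminaries}

Replacing $(\rho,u,H)(t)$ by $(\rho,u/\mu,H/\mu)(t/\mu)$, we may take $\mu=1$. We write $\|\cdot\|$ for the $L^2$ norm and set
\[
\rho_*\triangleq r^{-\alpha},\qquad y\triangleq rt^{-1/\beta},\qquad w\triangleq\frac{r^\beta}{\beta^2t},\qquad\phi\triangleq\frac1{1+w},\qquad\vartheta\triangleq\frac w{1+w}.
\]
Since $1<\beta<2$,
\begin{equation}\label{wt}
y^\gamma\rho_*^{1/2}\,r\phi=t^{1/2}y^{\gamma+\beta/2}\phi\le Ct^{1/2}\qquad\text{for }|\gamma|\le\tfrac12.
\end{equation}
For $\varrho\in\{\rho_*,\rho_0\}$, the space $L^2_\varrho=L^2(\varrho\,dx)$ has inner product $\langle\cdot,\cdot\rangle_\varrho$ and norm $\|\cdot\|_\varrho$. For $\varrho=\rho_*$ we use the subscript $*$.

A large integer $m$ will be fixed in Section 3. \emph{All functions are invariant, and all vector fields are equivariant, under rotation by $2\pi/m$.} A vector field is then a sum of modes $k\in m\mathbb Z$, where mode $k$ means that the polar components $v_r,v_\theta$ are proportional to $e^{ik\theta}$. Different modes, and their gradients, are orthogonal for every radial weight. Let $\cV_\varrho$ be the space of divergence-free fields with $\|v\|_\varrho+\|\na v\|<\infty$, and let $\mathcal H_\varrho$ be its closure in $L^2_\varrho$. For $v\in\cV_\varrho$ the component $v_r$ has zero mean on circles. Hence, for a radial function $\varphi$, we may define
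\[
\Psi[v]\triangleq-r\pa_\theta^{-1}v_r,\qquad\cC_\varphi v\triangleq\varphi v+\Psi[v]\na^\perp\varphi.
\]

\begin{lemma}\label{l-sym}
Let $m\ge2$ and $v\in\cV_\varrho$. Then $\dv\cC_\varphi v=0$, and
\begin{equation}\label{hardy}
\|v/r\|\le\|\na v\|,
\end{equation}
also when the norms are restricted to an annulus centered at the origin. If $v$ has mode $k\ne0$, then $v=\na^\perp\Psi[v]$, $\cC_\varphi v=\na^\perp(\varphi\Psi[v])$, and
\begin{equation}\label{comm}
|\cC_\varphi v-\varphi v|\le\frac{|r\varphi'|}{|k|}|v|,\qquad|\na\cC_\varphi v-\varphi\na v|\le C\frac{|r\varphi'|+|r^2\varphi''|}{|k|}|\na v|.
\end{equation}
Smooth compactly supported fields are dense in $\cV_\varrho$.
\end{lemma}

\pf The divergence equals $\varphi'(v_r+r^{-1}\pa_\theta\Psi[v])=0$. By symmetry the Cartesian components of $v$ have zero mean on circles, so \eqref{hardy} is Wirtinger's inequality. For mode $k\ne0$, the identity $v=\na^\perp\Psi[v]$ follows from $\dv v=0$. Moreover $|\Psi[v]|\le r|v|/|k|$ and $r|\na v|\ge|ikv+v^\perp|\ge(|k|-1)|v|$, which give \eqref{comm}. For the last claim, apply $\cC_\varphi$ with cutoffs at large radii and then mollify. \epf

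The next estimate follows from Stein's theorem \cite{Stein} that the Riesz transforms are bounded on $L^2(\rr;r^{2e}dx)$ for $|e|<1$.

\begin{lemma}\label{l-stein}
Let $|e|<1$. If $\na v\in L^2$, $\dv v=0$ and $-\Delta v+\na p=g$ with $r^eg\in L^2$, then
\[
\|r^e\na^2v\|+\|r^e\na p\|\le C\|r^eg\|.
\]
\end{lemma}

\pf Since $\Delta^2v=-\na^\perp\operatorname{curl}g$, the tensor $\na^2v$ differs from a combination of fourth-order Riesz transforms of $g$ by a polynomial. Smooth averages of both terms over large discs tend to zero, so the polynomial vanishes. \epf

\begin{lemma}\label{l-sup}
For $v\in\cV_{\rho_0}$,
\[
\|(r^{-1}+\rho_0^{1/2})v\|_{L^\infty}\le CN,\qquad N\triangleq\|v\|_{\rho_0}+\|\na v\|+\|(1+r^{(\alpha-1)/2})\na^2v\|.
\]
\end{lemma}

\pf On $U_j=\{2^{-j-1}<r<2^{-j+1}\}$, $j\ge0$, we have $\|\na^2v\|_{L^2(U_j)}\le C2^{-j(1-\alpha)/2}N$. These numbers are summable. By Poincar\'e's inequality the means of $\na v$ over $U_j$ are therefore bounded by $CN$, and $\|\na v\|_{L^2(U_j)}\le C2^{-j}N$. The scaled embedding $H^2\subset L^\infty$ and \eqref{hardy} give $|v|\le C2^{-j}N$ on $U_j$. For $r\ge2$, use the same embedding on unit discs together with the bounds on $\|v/r\|$ and $\|v\|_{\rho_0}$. \epf

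Let $0<T\le1$. For $F\in L^2(0,T;L^2_\varrho)$, denote by $G_\varrho F$ the variational solution, with values in $\cV_\varrho$, of
\[
\varrho v_t-\Delta v+\na p=\varrho F,\qquad\dv v=0,\qquad v(0)=0.
\]
For $b>1$ put
\[
\|F\|_{Y_b^\gamma(\varrho)}^2\triangleq\int_0^Tt^{1-2b}\|y^\gamma F\|_\varrho^2\,dt,\qquad\|v\|_{Z_b}^2\triangleq\int_0^Tt^{-2b}\|\na v\|^2dt.
\]
By Fubini's theorem, for $g_1,g_2\ge0$ and $l\ge0$,
\begin{equation}\label{mono}
\int_0^tg_1\le\int_0^tg_2\ \text{ for all }t\le T\quad\Longrightarrow\quad\int_0^Tt^{-l}g_1\,dt\le\int_0^Tt^{-l}g_2\,dt.
\end{equation}

\begin{lemma}\label{l-stokes}
Let $m$ exceed a suitable absolute constant, and let $|\gamma|\le\frac12$ and $b>1$. Then $v=G_\varrho F$ satisfies, with $C$ independent of $T$,
\begin{gather}
\|v\|_{Z_b}+\sup_{0<t\le T}t^{1/2-b}\|\na v\|\le C\|F\|_{Y_b^0(\varrho)},\label{st1}\\
\|v_t\|_{Y_b^\gamma(\varrho)}+\|v/t\|_{Y_b^\gamma(\varrho)}\le C\|F\|_{Y_b^\gamma(\varrho)}.\label{st2}
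\end{gather}
\end{lemma}

\pf Testing with $v_t$ gives $\|\na v(t)\|^2\le\int_0^t\|F\|_\varrho^2\,ds$, and \eqref{st1} follows.

For \eqref{st2}, consider the resolvent equation $\lambda\varrho v-\Delta v+\na p=\varrho F$ with $\re\lambda>0$, one mode at a time. Put $\varphi=\big(\frac{r+\epsilon}{1+\epsilon r}\big)^{2\gamma}$ with $0<\epsilon<1$. This weight is bounded, lies between $1$ and $r^{2\gamma}$, and satisfies $|r\varphi'|\le\varphi$ and $|r^2\varphi''|\le C\varphi$. Set $I=\int\varphi\varrho|v|^2$ and $J=\int\varphi|\na v|^2$, and test with $\cC_\varphi v$. For a mode $k\ne0$, \eqref{comm} gives
\[
|\lambda I+J|\le\frac Cm(|\lambda|I+J)+C\|\varphi^{1/2}F\|_\varrho I^{1/2}.
\]
For $k=0$ we have $v=v_\theta e_\theta$ and $\cC_\varphi v=\varphi v$. The first term on the right is then replaced by $\int|\varphi'||\pa_rv_\theta||v_\theta|\le J/2$. Since $|\lambda I+J|\ge(|\lambda|I+J)/\sqrt2$, in both cases $|\lambda|I^{1/2}\le C\|\varphi^{1/2}F\|_\varrho$. Summing over the modes and letting $\epsilon\to0$, we find $\|r^\gamma\lambda v\|_\varrho\le C\|r^\gamma F\|_\varrho$.

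For the evolution problem, the Laplace transform, Plancherel's theorem and causality now give
\[
\int_0^t\|r^\gamma v_t\|_\varrho^2\,ds\le C\int_0^t\|r^\gamma F\|_\varrho^2\,ds\qquad(t\le T).
\]
Apply \eqref{mono} with $l=2b-1+2\gamma/\beta>0$. The bound on $v/t$ follows from Hardy's inequality in time. \epf

We also need the following consequence of \cite[Corollary IV.2.11]{EN}.

\begin{lemma}\label{l-en}
Let $S(\tau)$ be a strongly continuous semigroup on a complex Hilbert space, with growth bound $a=\lim_{\tau\to\infty}\tau^{-1}\log\|S(\tau)\|>0$. Suppose that $S(\tau)$ is the sum of a compact operator and an operator whose norm is bounded independently of $\tau$. Then the generator has an eigenvalue with real part $a$.
\end{lemma}

We finish with the rotationally symmetric solutions. The field $\omega(r,t)x^\perp$ has acceleration $\omega_tx^\perp-\omega^2x$. It solves the Navier--Stokes equations with the radial density $\varrho$ when
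\begin{equation}\label{swirl}
\varrho\,\omega_t=\Delta_4\omega\triangleq\omega_{rr}+\tfrac3r\omega_r.
\end{equation}
Put $n=2/\beta\in(1,2)$ and
\[
\Omega(w)\triangleq n\int_0^1e^{-ws}(1-s)^{n-1}ds,\qquad\omega_*\triangleq\frac Rt\Omega(w).
\]
Integrating $\pa_s[e^{-ws}s(1-s)^n]$ over $(0,1)$ gives $w\Omega''+(1+n+w)\Omega'+\Omega=0$. This says that $\omega_*$ solves \eqref{swirl} with $\varrho=\rho_*$. An integration by parts gives
\[
w\Omega=n-n(n-1)\int_0^1e^{-ws}(1-s)^{n-2}ds.
\]
Hence $\omega_*$ increases to $2\beta Rr^{-\beta}$ as $t\downarrow0$. From the two integral formulas,
\begin{equation}\label{Om}
C^{-1}\vartheta\le1-\Omega\le C\vartheta,\quad0<\Omega\le C\phi,\quad|w\Omega'|\le C\vartheta\phi,\quad|(w\Omega)'|+|w(w\Omega)''|\le C\phi^2.
\end{equation}
Let $u_*=\omega_*x^\perp$, and let $A_*$ be its acceleration. As $\pa_t\omega_*=-Rt^{-2}(w\Omega)'$, for $R\ge1$ we have
\begin{equation}\label{ustar}
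r^{-1}|u_*|+|\na u_*|\le CR\,t^{-1}\phi,\qquad r^{-1}|A_*|\le CR^2t^{-2}\phi.
\end{equation}
The constants in \eqref{Om} and \eqref{ustar} depend only on $\alpha$.

Fix $r_0\in(0,\frac12]$ with $\chi=1$ on $[0,r_0]$. Let $\one$ be the indicator function of $\{r\le r_0\}$, and let $U=\{r_0<r<1\}$.

\begin{lemma}\label{l-base}
There is a solution $\omega$ of \eqref{swirl} with $\varrho=\rho_0$ on $0<t\le1$ such that $\bar u=\omega x^\perp$ and its acceleration $\bar A$ satisfy
\begin{equation}\label{base}
r^{-1}|\bar u-\one u_*|+|\na\bar u-\one\na u_*|+r^{-1}|\bar A-\one A_*|\le\frac C{1+r^2},\qquad\|\na\bar u\|\le Ct^{1/\beta-1},
\end{equation}
where $C$ depends on the data. Moreover $\bar u(t)\to u_0$ in $L^2_{\rho_0}$ as $t\to0$, and $\|\na^2\bar u\|+\|\bar A\|_{\rho_0}$ is bounded for $t$ away from zero.
\end{lemma}

\pf Write $\omega=\chi\omega_*+\tilde\omega$, where
\[
\rho_0\tilde\omega_t-\Delta_4\tilde\omega=g\triangleq[\Delta_4,\chi]\omega_*,\qquad\tilde\omega(0)=0.
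\]
We solve this as a radial problem in $\mathbb R^4$, by exhaustion with Dirichlet problems on balls. The source is supported in $\overline U$, and $g$ and $g_t$ are bounded up to $t=0$ by \eqref{Om}.

Let $B=(1+r^2)^{-5/2}$ if $\kappa\le2$, and $B=(1+r^2)^{-1}$ if $\kappa>2$. In both cases $\Delta_4B\le C\rho_0B$ and $\int_0^\infty\rho_0Br^3dr<\infty$. The function $\tilde\omega_t$ solves the same equation with source $g_t$ and initial value $g(0)/\rho_0$. Comparison with $Ce^{Ct}B$ yields $|\tilde\omega_t|\le CB$, and so $|\tilde\omega|\le CtB$. From $r^3\tilde\omega_r=\int_0^r(\rho_0\tilde\omega_t-g)s^3ds$ we get $|r\tilde\omega_r|\le C\min\{r^\beta,r^{-2}\}$. The assertions follow from these bounds, \eqref{swirl}--\eqref{ustar} and dominated convergence. \epf

\section{A priori estimates}

This section concerns the linearization at $(\rho_*,u_*)$. A radial displacement $\xi$ changes the density by $\alpha\rho_*\xi/r$ to first order. The linearized system with a force $F$ is therefore
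\begin{equation}\label{lin}
\begin{cases}
\rho_*\big(v_t+u_*\cdot\na v+v\cdot\na u_*+\alpha r^{-1}\xi A_*\big)-\Delta v+\na p=\rho_*F,\qquad\dv v=0,\\
\xi_t+\omega_*\pa_\theta\xi=v_r.
\end{cases}
\end{equation}
When $\xi$ vanishes at $t=0$, it is given by
\begin{equation}\label{xi}
\xi[v](r,\theta,t)\triangleq\int_0^tv_r\Big(r,\theta-\int_s^t\omega_*(r,s')\,ds',s\Big)ds.
\end{equation}
We set
\begin{gather*}
\cK v\triangleq u_*\cdot\na v+v\cdot\na u_*+\alpha r^{-1}\xi[v]A_*,\\
D[v](t)\triangleq\|\na v(t)\|+\frac1t\int_0^t\Big(1+\log\frac ts\Big)\|\na v(s)\|\,ds.
\end{gather*}
By Minkowski's inequality, $\int_0^Tt^{-2b}D[v]^2dt\le C\|v\|_{Z_b}^2$. The change of variables in \eqref{xi} preserves area and $r$, and by \eqref{ustar} its Lipschitz constant is at most $1+CR\log(t/s)$. Hence \eqref{wt}, \eqref{hardy} and \eqref{ustar} give, for $|\gamma|\le\frac12$ and $b>1$,
\begin{equation}\label{K}
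\sup_{s\le t}\|\na\xi[v](s)\|\le C_R\,tD[v](t),\qquad\|\cK v\|_{Y_b^\gamma(\rho_*)}\le C_R\|v\|_{Z_b}.
\end{equation}
The dilations $\cD_tV\triangleq t^{-1/2}V(t^{-1/\beta}\,\cdot)$ are unitary on $L^2_{\rho_*}$. They satisfy $t\pa_t\cD_t=-\cD_t\Lambda$, where $\Lambda\triangleq\frac12+\frac1\beta r\pa_r$ is skew-adjoint.

Our goal is the following result.

\begin{proposition}\label{pro}
There are $m$ and $R_0$, depending only on $\alpha$, such that Lemma \ref{l-stokes} applies and, for every $R\ge R_0$, some number $a\ge2$ has the following two properties.

{\rm(i)} There are $\lambda\in\mathbb C$ with $\re\lambda=a$ and a nonzero $V\in\cV_{\rho_*}$, of a single mode $k\ne0$, such that $v=t^\lambda\cD_tV$ satisfies $v=-G_{\rho_*}\cK v$.

{\rm(ii)} For $b>a$ there is a real linear operator $\mathcal S$ on $Y_b^0(\rho_*)$ such that $v=\mathcal SF$ satisfies
\[
v=G_{\rho_*}(F-\cK v),\qquad\|v\|_{Z_b}\le C\|F\|_{Y_b^0(\rho_*)},
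\]
with $C$ independent of $T$.
\end{proposition}

The proof comes after three lemmas. On compact time intervals in $(0,\infty)$, the coefficients $\rho_*^{1/2}u_*$, $\na u_*$ and $A_*/r$ are bounded. So \eqref{lin} is well posed there in $\mathcal H_{\rho_*}\times L^2_{\rho_*}$, by the variational theory for $v$, characteristics for $\xi$, and Picard iteration. Since $\dv(\rho_*u_*)=0$, the energy identity reads
\begin{equation}\label{linen}
\frac12\frac d{dt}\|v\|_*^2+\|\na v\|^2=\re\langle F-v\cdot\na u_*-\alpha r^{-1}\xi A_*,v\rangle_*.
\end{equation}
By scale invariance, the solutions with $F=0$ define a strongly continuous semigroup
\[
S(\tau)\big(v(1),\xi(1)\big)\triangleq\big(\cD_t^{-1}v(t),\,t^{-1}\cD_t^{-1}\xi(t)\big),\qquad t=e^\tau.
\]
It preserves each mode. We denote its growth bound by $a$.

\begin{lemma}\label{l-comp}
$S(\tau)$ is the sum of a compact operator and an operator of norm at most $2$.
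\end{lemma}

\pf Let $v^0$ solve $\rho_*v^0_t-\Delta v^0+\na p=0$, and let $\xi^0$ solve the second equation of \eqref{lin} with source $v^0_r$, with the same data as $(v,\xi)$ at $t=1$. Then
\[
\|v^0(t)\|_*\le\|v(1)\|_*,\qquad\|\xi^0(t)\|_*\le\|\xi(1)\|_*+(t-1)\|v(1)\|_*.
\]
This part of $S(\tau)$ thus has norm at most $2$.

Now let the data tend weakly to zero. Then $\tilde v=v-v^0$ is bounded in $L^\infty(1,e^\tau;\mathcal H_{\rho_*})\cap L^2(1,e^\tau;\cV_{\rho_*})$ and tends weakly to zero at each time. Multiplication by $\phi_1\triangleq\phi^{1/2}|_{t=1}$ is compact from $\cV_{\rho_*}$ to $L^2_{\rho_*}$, by Rellich's theorem and the decay of $\phi_1$. Hence for every $\epsilon>0$ there are finitely many $e_j\in\mathcal H_{\rho_*}$ such that
\[
\|\phi_1W\|_*\le\epsilon\|W\|_{\cV_{\rho_*}}+\sum_j|\langle W,e_j\rangle_*|\qquad(W\in\cV_{\rho_*}).
\]
It follows that $\phi_1\tilde v\to0$ in $L^2(1,e^\tau;L^2_{\rho_*})$. By \eqref{ustar}, the energy estimate for $\tilde v$ gives
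\[
\sup_{1\le t\le e^\tau}\|\tilde v\|_*^2\le C(R,\tau)\int_1^{e^\tau}\big(\|\na v\|+\|v\|_*+\|\xi\|_*\big)\|\phi_1\tilde v\|_*\,dt\to0.
\]
Then $\xi-\xi^0\to0$ as well, so the remaining part of $S(\tau)$ is compact. \epf

It remains to show that $a$ is large. Until the end of Lemma \ref{l-growth}, all coefficients are evaluated at $t=1$. The constant $C$ depends only on $\alpha$, and $C_m$ depends only on $\alpha$ and $m$.

A field $V\in\cV_{\rho_*}$ of mode $m$ can be written as
\[
V=(2\pi)^{-1/2}\na^\perp\big(r^{\alpha/2}f(z)e^{im\theta}\big),\qquad z=\log r,\quad f\in H^1(\mathbb R).
\]
We call $f$ the profile of $V$. After integration in $\theta$, the measure $\rho_*|V|^2dx$ becomes $(|f'+\frac\alpha2f|^2+m^2|f|^2)\,dz$. If $W$ has profile $g$ and $M^2\triangleq m^2+\alpha^2/4$, integration by parts gives
\begin{equation}\label{inner}
\begin{gathered}
\langle V,W\rangle_*=\int(f'\bar g'+M^2f\bar g)\,dz,\\
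\langle V_r,W_r\rangle_*=m^2\int f\bar g\,dz,\qquad\langle V^\perp,W\rangle_*=-i\alpha m\int f\bar g\,dz.
\end{gathered}
\end{equation}
The form associated with inviscid rigid rotation is therefore
\begin{equation}\label{bform}
\mathfrak b(V,W)\triangleq\langle sV+2V^\perp,W\rangle_*-\frac\alpha s\langle V_r,W_r\rangle_*=s\int\big(f'\bar g'+d(s)f\bar g\big)dz,
\end{equation}
where $d(s)\triangleq M^2-2i\alpha ms^{-1}-\alpha m^2s^{-2}$. The function $d$ has the simple zero
\[
s_0=\frac m{M^2}\Big(\sqrt{\alpha M^2-\alpha^2}+i\alpha\Big),
\]
and $s_0\to\sqrt\alpha$ as $m\to\infty$. Put
\[
L\triangleq\beta^{-1}\log R,\qquad\mathbb D\triangleq\{E\in\mathbb C:|E-\pi^2|\le1\}.
\]
For fixed $m$ and large $R$, the equation
\begin{equation}\label{sE}
d(s)=-EL^{-2}
\end{equation}
defines a function $s=s(E)$ that is holomorphic near $\mathbb D$ and tends uniformly to $s_0$ as $R\to\infty$. If $m$, and then $R$, are large enough, we have
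\begin{equation}\label{sector}
|s|\le2,\qquad\re s-|\im s|\ge\tfrac34\sqrt\alpha,\qquad\re\frac{(1-i)\alpha}{s(s-iq)}\ge-\frac12\quad\text{for all }q\ge0.
\end{equation}
Indeed, the last expression is nonnegative at $s=\sqrt\alpha$, and it is continuous in $s$ there, uniformly in $q$.

Suppose for the moment that
\begin{equation}\label{contra}
a<\tfrac12\sqrt\alpha\,R.
\end{equation}
Then $\lambda\triangleq R(s-im)$ has real part greater than $a$. For $F\in\cV_{\rho_*}$ of mode $m$, the pair
\begin{equation}\label{res}
(V,\eta/R)\triangleq R\int_0^\infty e^{-\lambda\tau}S(\tau)(F,0)\,d\tau
\end{equation}
is well defined and holomorphic in $E$. By Duhamel's formula, $v=t^\lambda\cD_tV$ and $\xi=R^{-1}t^{\lambda+1}\cD_t\eta$ solve \eqref{lin} with force $Rt^{\lambda-1}\cD_tF$. In particular $V\in\cV_{\rho_*}$.

\begin{lemma}\label{l-coer}
Let $m$ be large depending on $\alpha$, let $R$ be large depending on $\alpha$ and $m$, and assume \eqref{contra}. For $E\in\mathbb D$, the field $V$ in \eqref{res} and its profile $f$ satisfy
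\begin{gather}
\|V\|_*\le C\|\phi V\|_*+C\|F\|_*,\label{far}\\
\int\phi\Big(|f'|^2+\vartheta|f|^2+\frac{e^{-\beta z}}R|f|^2\Big)dz+\frac1R\int\phi|\na V|^2dx\le C_mL^{-2}\|V\|_*^2+C_m\|F\|_*\|V\|_*.\label{coer}
\end{gather}
\end{lemma}

\pf Put $q\triangleq m(1-\Omega)\in[0,m]$. In polar components, $u_*\cdot\na V=R\Omega(imV+V^\perp)$ and $V\cdot\na u_*=R(\Omega V^\perp+\beta w\Omega'V_re_\theta)$. So \eqref{lin} at $t=1$ becomes
\begin{gather}
\big(s-iq+R^{-1}(1-\Lambda)\big)\eta=V_r,\label{eta}\\
\begin{split}
\rho_*\Big[\Big(s-iq-\frac\Lambda R\Big)V+2\Omega V^\perp+\beta w\Omega'V_re_\theta&-\alpha\eta\Big(\Omega^2e_r+\frac{(w\Omega)'}Re_\theta\Big)\Big]\\
&-\frac1R\Delta V+\na p=\rho_*F.
\end{split}\label{Veq}
\end{gather}
As $\Lambda$ is skew-adjoint, the operator in \eqref{eta} has an inverse of norm at most $1/\re s$. Thus $\|\eta\|_*\le C\|V\|_*$. Then \eqref{linen} and \eqref{ustar} give
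\[
\re s\,\|V\|_*^2\le C\|V\|_*\|\phi V\|_*+\|F\|_*\|V\|_*,
\]
which proves \eqref{far}.

Next we eliminate $\eta$. Incompressibility gives $r\pa_rV_r=-V_r-imV_\theta$, and $|r\pa_rq|\le Cm$. Hence $\eta_0\triangleq V_r/(s-iq)$ satisfies $\|(1-\Lambda)\eta_0\|_*\le C_m\|V\|_*$. Applying the same inverse to the equation for $\eta-\eta_0$, we obtain
\[
\|\eta-\eta_0\|_*\le C_mR^{-1}\|V\|_*.
\]
We insert this in \eqref{Veq} and use \eqref{Om} together with
\[
-\frac{\alpha\Omega^2}{s-iq}=-\frac\alpha s-\frac{iq\alpha}{s(s-iq)}+\frac{\alpha(1-\Omega^2)}{s-iq}.
\]
For every $W\in\cV_{\rho_*}$ of mode $m$ with $r\rho_*W\in L^2$, the result is
\begin{equation}\label{form}
\mathfrak b(V,W)+\mathfrak p(V,W)+\frac1R\int\na V:\na\overline W\,dx=\langle F,W\rangle_*+\mathfrak e(W),
\end{equation}
where
\begin{gather*}
\mathfrak p(V,W)\triangleq-i\int\rho_*q\Big(V\cdot\overline W+\frac\alpha{s(s-iq)}V_r\overline{W_r}\Big)dx,\\
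|\mathfrak e(W)|\le C\int\rho_*\vartheta|V||W|\,dx+\frac{C_m}R\|V\|_*\|W\|_*+\frac CR\int\rho_*r|\na V||W|\,dx.
\end{gather*}

Choose $W=\cC_\phi V$, whose profile is $\phi f$. Multiply \eqref{form} by $1+i$ and take the real part. Write
\[
I\triangleq\int\rho_*\phi\vartheta|V|^2dx,\qquad J\triangleq\frac1R\int\phi|\na V|^2dx.
\]
Since $|r\pa_r\phi|+|r^2\pa_r^2\phi|\le C\vartheta\phi$, \eqref{comm} gives
\[
|W-\phi V|\le\frac Cm\vartheta\phi|V|,\qquad|\na W-\phi\na V|\le\frac Cm\phi|\na V|.
\]
Using \eqref{bform}--\eqref{sector} and $q\ge m\vartheta/C$, we find
\begin{align*}
\re\big[(1+i)\mathfrak b(V,W)\big]&\ge\frac34\sqrt\alpha\int\phi|f'|^2dz-CI-CL^{-2}\|V\|_*^2,\\
\re\big[(1+i)\mathfrak p(V,W)\big]&\ge\frac12\int\rho_*\phi q|V|^2dx-CI\ge\Big(\frac mC-C\Big)I,\\
\re\Big[\frac{1+i}R\int\na V:\na\overline W\,dx\Big]&\ge\Big(1-\frac Cm\Big)J.
\end{align*}
Because $\rho_*r^2\phi=\beta^2\vartheta$ is bounded, Young's inequality gives
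\[
\sqrt2\,|\mathfrak e(W)|\le CI+\tfrac14J+C_mR^{-1}\|V\|_*^2.
\]
For large $m$, the terms $CI$ are absorbed. Finally $R^{-1}\le CL^{-2}$, and
\[
\int\phi|\na V|^2dx\ge\int\phi r^{-\beta}\rho_*|V|^2dx\ge\int\phi e^{-\beta z}|f|^2dz.
\]
This proves \eqref{coer}. \epf

We now fix $m$ so that Lemmas \ref{l-stokes} and \ref{l-coer} both apply.

\begin{lemma}\label{l-growth}
For all sufficiently large $R$, one has $a\ge\frac12\sqrt\alpha\,R$.
\end{lemma}

\pf Suppose that \eqref{contra} holds along a sequence $R\to\infty$. For $g\in C_c^\infty(-1,0)$, let $W_g$ be the field with profile $L^{-1/2}g(z/L)$. Its norm in $L^2_{\rho_*}$ stays bounded as $R\to\infty$. Fix a nonnegative $g_0\in C_c^\infty(-1,0)$ with $g_0\not\equiv0$.

First, we identify the limiting problem. Consider bounded sequences $V\in L^2_{\rho_*}$ given by \eqref{res}, with $E=E_R\to E_\infty$ and $F=\epsilon_RL^{-2}W_{g_0}$, where $\epsilon_R\to\epsilon$. The right side of \eqref{coer} is then $O(L^{-2})$. Set
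\[
\Phi_R(z)\triangleq L^{1/2}(\phi^{1/2}f)(Lz).
\]
Since $|\pa_z\phi^{1/2}|^2\le C\vartheta\phi$, \eqref{coer} shows that $\Phi_R$ is bounded in $H^1(\mathbb R)$. Moreover $\vartheta+e^{-\beta z}/R\ge1/C$ outside $(-L,0)$, so $\Phi_R\to0$ in $L^2(\mathbb R\setminus(-1,0))$. Along a subsequence, $\Phi_R$ converges weakly in $H^1(\mathbb R)$ and strongly in $L^2(\mathbb R)$ to some $\Phi\in H_0^1(-1,0)$. By \eqref{far} and \eqref{coer},
\begin{equation}\label{nonzero}
\limsup\|V\|_*\le C_m\|\Phi\|_{L^2(-1,0)}.
\end{equation}

Take $W=W_g$ in \eqref{form}. On its support, $R^{\delta-1}\le r^\beta\le R^{-\delta}$ for some $\delta=\delta(g)>0$. Consequently $\vartheta=O(R^{-\delta})$ there, and $\|\na W_g\|^2=O(R^{1-\delta})$. In addition $\int\phi|\na V|^2=O(R)$ by \eqref{coer}. Thus $\mathfrak p$, $\mathfrak e$ and the viscous term are all $O(R^{-\delta/2})=o(L^{-2})$. We multiply \eqref{form} by $L^2$ and use \eqref{inner}--\eqref{sE}. In the limit,
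\begin{equation}\label{dir}
s_0(-\Phi''-E_\infty\Phi)=\epsilon M^2g_0\ \text{ in }(-1,0),\qquad\Phi(-1)=\Phi(0)=0.
\end{equation}

Now let $V_R(E)$ be the field \eqref{res} for $F=L^{-2}W_{g_0}$. By the maximum principle for holomorphic functions, $Q_R\triangleq\max_{\mathbb D}\|V_R(E)\|_*$ is attained at a point $E_R\in\pa\mathbb D$. After passing to a subsequence, there are two cases.

If $Q_R\to\infty$, apply the first part to $V_R(E_R)/Q_R$. By \eqref{nonzero}, we obtain a nonzero solution of \eqref{dir} with $\epsilon=0$ and $|E_\infty-\pi^2|=1$. This is impossible, since the Dirichlet eigenvalues are $\pi^2,4\pi^2,\dots$.

If $Q_R$ is bounded, apply the first part to $V_R(\pi^2)$. We obtain a solution of \eqref{dir} with $\epsilon=1$ and $E_\infty=\pi^2$. Testing with $\sin\pi z$ gives $\int_{-1}^0g_0\sin\pi z\,dz=0$, which is again impossible. \epf

{\it Proof of Proposition \ref{pro}.} By Lemma \ref{l-growth} we can choose $R_0$ so that $a\ge2$ for $R\ge R_0$. Lemmas \ref{l-en} and \ref{l-comp} give an eigenvalue $\lambda$ with $\re\lambda=a$. Its eigenvector $(V,\Xi)$ may be taken of a single mode $k$. Then $v=t^\lambda\cD_tV$ and $\xi=t^{\lambda+1}\cD_t\Xi$ solve \eqref{lin} with $F=0$, and both vanish as $t\to0$. Hence $V\in\cV_{\rho_*}$ and $\xi=\xi[v]$, and in particular $V\ne0$.

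If $k=0$, then $v_r=0$ and $\xi=0$, so the right side of \eqref{linen} vanishes. This contradicts $\|v\|_*=t^a\|V\|_*$, and therefore $k\ne0$. Since $\|\na v\|=t^{a-1/2}\|\na V\|$, we have $v\in Z_b$ for $1<b<a$. Now (i) follows from \eqref{K} and uniqueness for the Stokes problem.

For (ii), define $(v,\xi)$ by Duhamel's formula for \eqref{lin}, starting from $t=0$. For $a<a'<b$,
\[
X(t)\triangleq\|v(t)\|_*+t^{-1}\|\xi(t)\|_*\le C\int_0^t(t/s)^{a'}\|F(s)\|_*\,ds.
\]
By the Cauchy--Schwarz inequality $X(t)=o(t^b)$ as $t\to0$, so $\xi=\xi[v]$. By Hardy's inequality, $\int_0^Tt^{-1-2b}X^2dt\le C\|F\|_{Y_b^0(\rho_*)}^2$. The right side of \eqref{linen} is at most $Ct^{-1}X^2+t\|F\|_*^2$. Multiplying \eqref{linen} by $t^{-2b}$ and integrating gives the bound in $Z_b$. \epf

\section{Proofs of Theorems \ref{t1} and \ref{t2}}

{\it Proof of Theorem \ref{t1}.} Let $a,\lambda,V$ be as in Proposition \ref{pro}, and put $b_\pm\triangleq a\pm\frac1{10}$. We use the operator $\mathcal S$ with $b=b_+$. Fix $c\in\mathbb C$ with $|c|\le1$. Constants may now depend on $\nu$ and on the data, but not on $c$ or $T$.

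The field $\bar H\triangleq e^{\nu t\Delta}H_0$ is a radial function times $x^\perp$. Hence $\bar u\cdot\na\bar H=\bar H\cdot\na\bar u$, and $\bar H\cdot\na\bar H$ is a gradient. So $(\rho_0,\bar u,\bar H)$ solves \eqref{mhd}. We look for further solutions of the form
\[
\rho=\rho_0(1+\sigma),\qquad u=\bar u+v,\qquad H=\bar H+h.
\]
All three perturbations will be determined by a single real vector field $F$ in the ball
\[
\mathcal B\triangleq\Big\{F:\int_0^Tt^{1-2b_+}\tn F^2dt\le1\Big\},\qquad\tn F\triangleq\|(1+y^{-1/2})F\|_{\rho_0}.
\]
In the estimates, $\psi=\psi(t)$ denotes a nonnegative function, which may change from line to line, such that
\begin{equation}\label{psi}
\int_0^Tt^{1-2b_-}\psi^2dt\le C
\end{equation}
with $C$ independent of $F\in\mathcal B$.

\medskip
{\it Step 1. The velocity.} Given $F\in\mathcal B$, define
\begin{equation}\label{ansatz}
v^{\rm o}\triangleq G_{\rho_0}F,\qquad v^{\rm i}\triangleq\re(ct^\lambda\cD_tV)-\mathcal S\cK v^{\rm o},\qquad v\triangleq\cC_\chi v^{\rm i}+v^{\rm o}.
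\end{equation}
By \eqref{st1}, \eqref{K} and Proposition \ref{pro},
\begin{equation}\label{fast}
\|v^{\rm o}\|_{Z_{b_+}}+\|\mathcal S\cK v^{\rm o}\|_{Z_{b_+}}\le C.
\end{equation}
Therefore $\hat v\triangleq v^{\rm i}+v^{\rm o}$ is bounded in $Z_{b_-}$. Proposition \ref{pro} also gives $v^{\rm i}=-G_{\rho_*}\cK\hat v$. Let $p^{\rm i}$ be the corresponding pressure, normalized to have zero mean on the annulus $U$. From \eqref{K} and \eqref{st2},
\[
\big\|y^{\pm1/2}\big(|v^{\rm i}_t|+|v^{\rm i}|/t+|\cK\hat v|\big)\big\|_*\le\psi.
\]
We have $r^{1/2}\le t^{1/4}y^{1/2}$. The estimate with the upper sign and Lemma \ref{l-stein} with $e=(1+\alpha)/2$ thus yield
\begin{equation}\label{ann}
\|v^{\rm i}_t\|_{L^2(U)}+\|\cK\hat v\|_{L^2(U)}+\|v^{\rm i}\|_{H^2(U)}+\|p^{\rm i}\|_{H^1(U)}\le t^{1/4}\psi.
\end{equation}
We also have $r^{-1/2}\le t^{-1/2}y^{-1/2}$. Apply Lemma \ref{l-stein} to $v^{\rm i}$ with $e=(\alpha-1)/2$, and to $v^{\rm o}$ with this exponent and with $e=0$. Since $\cC_\chi$ is bounded on $H^j(U)$ for $j=0,1,2$, Lemmas \ref{l-stokes} and \ref{l-sup} give
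\begin{equation}\label{vbd}
\begin{gathered}
\tn{v_t}\le\psi,\qquad D[v]\le t^{1/2}\psi,\qquad\|\na v\|\le Ct^{b_--1/2}\le Ct,\\
\|\na^2v\|+\|(r^{-1}+\rho_0^{1/2})v\|_{L^\infty}\le t^{-1/2}\psi.
\end{gathered}
\end{equation}
In particular, by \eqref{psi},
\begin{equation}\label{vr}
\int_0^t\|v/r\|_{L^\infty}ds\le Ct^{b_--1/2}\le Ct.
\end{equation}
Since $\rho_0=\rho_*$ on the support of $\chi$, the field $v$ satisfies
\begin{equation}\label{veq}
\rho_0v_t-\Delta v+\na p=\rho_0(F-\chi\cK\hat v)+\mathcal E,
\end{equation}
where the term
\[
\mathcal E\triangleq(\rho_*\pa_t-\Delta)\big(\Psi[v^{\rm i}]\na^\perp\chi\big)-[\Delta,\chi]v^{\rm i}+p^{\rm i}\na\chi
\]
is supported in $\overline U$.

\medskip
{\it Step 2. The density.} On compact subsets of $\rr\setminus\{0\}$, the field $\bar u$ is Lipschitz uniformly up to $t=0$. The field $v\in L^2(0,T;H^2_{\rm loc})$ is locally log-Lipschitz, with a constant that is integrable in time. By \eqref{vr}, $\log r$ changes by at most $Ct$ along a trajectory of $u=\bar u+v$. So $u$ has a unique flow $X_t$, consisting of area-preserving homeomorphisms of $\rr\setminus\{0\}$. Put
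\[
\rho\triangleq\rho_0\circ X_t^{-1},\qquad\sigma\triangleq\rho/\rho_0-1,\qquad\zeta\triangleq r-|X_t^{-1}|.
\]
Then $\rho=\rho_0(r-\zeta)$ and $\zeta_t+u\cdot\na\zeta=v_r$. Since $|r\rho_0'|\le C\rho_0$, for small $T$ we obtain
\begin{equation}\label{sigma}
|\sigma|\le C|\zeta|/r\le Ct,\qquad\one|\sigma-\alpha\zeta/r|\le C\zeta^2/r^2,\qquad\|\zeta/r\|\le C\int_0^t\|v/r\|\,ds\le CtD[v].
\end{equation}
With $\xi=\xi[v]$ we have
\[
(\pa_t+u\cdot\na)(\zeta-\xi)=-(u-u_*)\cdot\na\xi,
\]
and $|u-u_*|/r\le C+|v|/r$ by \eqref{base}. Integration along trajectories, \eqref{K} and \eqref{vr} give $\|(\zeta-\xi)/r\|\le Ct^2D[v]$. Together with \eqref{sigma}, this shows that
\begin{equation}\label{sigma2}
\|\one(\sigma-\alpha\xi/r)\|\le Ct^2D[v].
\end{equation}

\medskip
{\it Step 3. The magnetic field.} Let $h$ solve the linear problem
\begin{equation}\label{heq}
h_t-\nu\Delta h+u\cdot\na h-h\cdot\na u=\bar H\cdot\na v-v\cdot\na\bar H,\qquad h(0)=0.
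\end{equation}
Put $\Gamma=(1+r^2)^{\kappa/4}$ and $\tilde h=\Gamma h$. We have $|u\cdot\na\log\Gamma|\le C|v|/r$, and $\bar H$ is rapidly decreasing. So \eqref{hardy}, \eqref{base} and \eqref{vbd} give
\[
\|\tilde h_t-\nu\Delta\tilde h+u\cdot\na\tilde h\|\le Ct^{1/\beta-1}\|\tilde h\|_{L^\infty}+C\|\tilde h\|_{H^1}+C\|\na v\|.
\]
Test with $\tilde h-\Delta\tilde h$. The transport term contributes at most $C\|\na u\|\|\na\tilde h\|\|\na^2\tilde h\|$. Using $\|\tilde h\|_{L^\infty}\le C\|\tilde h\|_{H^1}^{1-\epsilon}\|\tilde h\|_{H^2}^\epsilon$, we arrive at
\[
\frac d{dt}\|\tilde h\|_{H^1}^2+\nu\|\tilde h\|_{H^2}^2\le Ct^{-\frac{2-2/\beta}{1-\epsilon}}\|\tilde h\|_{H^1}^2+C\|\na v\|^2.
\]
Since $2-2/\beta<1$, the coefficient is integrable for small $\epsilon$. By Gronwall's inequality,
\[
\|\tilde h(t)\|_{H^1}^2+\int_0^t\|\tilde h\|_{H^2}^2ds\le C\int_0^t\|\na v\|^2ds.
\]
This estimate gives the existence of $h$, by approximation of the coefficients. The $L^2$ energy estimate gives uniqueness, and also $\dv h=0$, because $\dv h$ solves a homogeneous transport-diffusion equation. By \eqref{mono},
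\begin{equation}\label{hbd}
\|\Gamma h\|_{H^1}\le C,\qquad\|\Gamma h\|_{H^2}\le t^{1/2}\psi.
\end{equation}

\medskip
{\it Step 4. The momentum equation.} Write $Bv\triangleq\bar u\cdot\na v+v\cdot\na\bar u$ and $B_*v\triangleq u_*\cdot\na v+v\cdot\na u_*$. After subtracting the equation for $(\rho_0,\bar u,\bar H)$, the momentum equation becomes
\[
\rho_0v_t-\Delta v+\na p=-\rho_0\big[Bv+\sigma\bar A+\sigma(v_t+Bv)+(1+\sigma)v\cdot\na v\big]+H\cdot\na h+h\cdot\na\bar H.
\]
On $\{r\le r_0\}$ we have $\hat v=v$, and hence $\cK\hat v=\cK v$. In view of \eqref{veq}, the momentum equation holds if $F=\mathcal N(F)\triangleq\sum_{j=1}^5N_j$, where
\begin{align*}
N_1&=(\chi-\one)\cK\hat v-\mathcal E/\rho_0,&N_2&=\one(B_*v+\sigma A_*)-(Bv+\sigma\bar A),\\
N_3&=\one(\alpha\xi/r-\sigma)A_*,&N_4&=-\sigma(v_t+Bv)-(1+\sigma)v\cdot\na v,\\
N_5&=(H\cdot\na h+h\cdot\na\bar H)/\rho_0.
\end{align*}
We bound these terms in turn. As $y\ge r$,
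\begin{equation}\label{wt2}
\rho_0^{1/2}(1+y^{-1/2})\le C(r^{-1}+\rho_0^{1/2}),\qquad\rho_0^{-1/2}(1+y^{-1/2})\le C\Gamma(1+r^{-1/2}).
\end{equation}
First, \eqref{ann} gives $\tn{N_1}\le t^{1/4}\psi$. Next, by \eqref{base} and \eqref{sigma},
\[
|N_2|\le\frac{Cr}{1+r^2}\Big(|\na v|+\frac{|v|}r+\frac{|\zeta|}r\Big),
\]
so $\tn{N_2}\le CD[v]\le t^{1/2}\psi$. By \eqref{wt}, \eqref{ustar} and \eqref{sigma2},
\[
\tn{N_3}\le Ct^{-3/2}\|\one(\sigma-\alpha\xi/r)\|\le t\psi.
\]
The bounds \eqref{wt}, \eqref{ustar} and \eqref{base} give $\tn{Bv}\le Ct^{-1/2}\|\na v\|\le\psi$. Hence, by \eqref{vbd}, \eqref{sigma} and \eqref{wt2},
\[
\tn{N_4}\le t\psi+C\|(r^{-1}+\rho_0^{1/2})v\|_{L^\infty}\|\na v\|\le t^{1/2}\psi.
\]
Finally $r^{-1/2}\in L^3_{\rm loc}$, so \eqref{wt2}, \eqref{hbd} and the H\"older and Sobolev inequalities give
\[
\tn{N_5}\le C(1+\|\Gamma h\|_{H^1})\|\Gamma h\|_{H^2}\le t^{1/2}\psi.
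\]
Altogether $\tn{\mathcal N(F)}\le t^{1/4}\psi$, and
\[
\int_0^Tt^{1-2b_+}\tn{\mathcal N(F)}^2dt\le CT^{1/2-2(b_+-b_-)}=CT^{1/10}.
\]
We fix $T$, independently of $c$, so small that $\mathcal N(\mathcal B)\subset\mathcal B$ and $|\sigma|\le\frac12$.

The set $\mathcal B$ is convex, and it is compact and metrizable in the weak topology. Let $F_j\rightharpoonup F$ in $\mathcal B$. The quantities in Step 1, and also $\xi[v]$, are bounded affine functions of $F$, so they converge weakly. By \eqref{vbd} and the Aubin--Lions lemma, $v_j\to v$ strongly in $L^2(0,T;H^1_{\rm loc}\cap L^\infty_{\rm loc})$. The Arzel\`a--Ascoli theorem and the uniqueness of trajectories show that the flows and their inverses converge pointwise. Thus $\sigma_j\to\sigma$ pointwise and boundedly. By \eqref{hbd}, the Aubin--Lions lemma and uniqueness for \eqref{heq}, $h_j\to h$ in $L^2(0,T;H^1_{\rm loc})$. It follows that $\mathcal N(F_j)\to\mathcal N(F)$ in distributions away from $x=0$, and hence weakly in $\mathcal B$. The Schauder--Tychonoff theorem provides a fixed point. We denote the resulting triple by $(\rho^c,u^c,H^c)$.

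\medskip
{\it Step 5. Regularity and energy equality.} Let $\dot u=u_t+u\cdot\na u$. By construction, the mass and induction equations hold, and
\[
\rho\dot u-\Delta u+\na\big(P+\tfrac12|H|^2\big)=H\cdot\na H.
\]
Lemma \ref{l-base} and the estimates above show that $\sqrt\rho\,u_t$, $\sqrt\rho\,\dot u$, $\rho\dot u$, $\na^2u$ and $\na^2H$ belong to $L^2(\tau,T;L^2)$ for $\tau>0$. The same is then true of $\na P$.

For $t>0$, the function $u(X_t,t)$ is absolutely continuous along almost every trajectory. Changing variables by $X_t$ gives $\rho\dot u=(\rho u)_t+\dv(\rho u\otimes u)$ in distributions on $\rr\times(0,T)$. It also gives $\frac12\frac d{dt}\int\rho|u|^2=\int\rho\dot u\cdot u$. By the density statement in Lemma \ref{l-sym}, we may test the momentum equation with $u(t)\in\cV_{\rho_0}$. We may also test the induction equation with $H$, using radial cutoffs and \eqref{vr}. This gives
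\begin{gather*}
\frac12\frac d{dt}\int\rho|u|^2dx+\|\na u\|^2=-\int(H\cdot\na u)\cdot H\,dx,\\
\frac12\frac d{dt}\|H\|^2+\nu\|\na H\|^2=\int(H\cdot\na u)\cdot H\,dx.
\end{gather*}
As $t\to0$, we have $\sigma\to0$ uniformly, $u\to u_0$ in $L^2_{\rho_0}$, and $H\to H_0$ in $L^2$. Hence \eqref{ic} holds, and the sum of the two identities gives \eqref{energy} with equality. Continuity of $\sqrt{\rho_0}\,u$ for $t>0$ follows from the bound on $u_t$, and that of $H$ from its weak continuity and the second identity. This proves \eqref{reg}.

\medskip
{\it Step 6. The solutions are distinct.} Let $c\ne c'$. On $\{r<r_0\}$, \eqref{ansatz} and \eqref{fast} show that $u^c-u^{c'}$ is the sum of $\re((c-c')t^\lambda\cD_tV)$ and a field with finite $Z_{b_+}$ norm. The modes $k$ and $-k$ are orthogonal, so as $t\to0$
\[
\big\|\na\re\big((c-c')t^\lambda\cD_tV\big)\big\|_{L^2(r<r_0)}^2=\big(\tfrac12+o(1)\big)|c-c'|^2\,t^{2a-1}\|\na V\|^2.
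\]
Since $b_+>a$, this function is not integrable against $t^{-2b_+}dt$ on any interval $(0,T')$. Therefore $u^c\ne u^{c'}$ on every such interval, and Theorem \ref{t1} is proved. \epf

{\it Proof of Theorem \ref{t2}.} Apply Theorem \ref{t1} with $\alpha<\min\{1,2/p\}$, $R=R_0(\alpha)$ and $H_0=0$. Then $H^c=0$, by uniqueness for \eqref{heq}. The choice $\kappa=5$ gives the last assertion.

For the first assertion, take $\kappa=0$ and $\rho_0\ge\frac12$, with $\rho_0=\frac12$ for $r\ge2$. Choose $0\le\chi\le1$ with support so small that $\|\sqrt{\rho_0}\,u_0\|<\varepsilon/2$. For $\delta>0$, the transformation
\[
(\rho,u)(x,t)\longmapsto\Big(2\rho,\frac u{2\delta}\Big)\Big(\frac x\delta,\frac t{2\delta^2}\Big)
\]
preserves the equations and the energy equality, and it halves the energy. The new initial density is at least $1$. It differs from $1$ by a compactly supported function whose $L^p$ norm is $O(\delta^{2/p})$. It remains to take $\delta$ small. \epf

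\end{document}
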